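# Pólya's inequalities in convex billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Pólya's conjecture at high energy for every convex body in $\mathbb R^d$, with Dirichlet or Neumann boundary condition. Nothing is assumed about smoothness or periodic billiard orbits, and the energy threshold depends only on the dimension and the inradius. In the plane, an adiabatic comparison of quadratic forms handles narrow domains. As a result, the conjecture holds for all planar convex domains beyond one absolute index, and for all eigenvalues of the sufficiently elongated ones.

## 1. Introduction

We investigate the sign of the remainder in Weyl's law. Let $\lambda_1\le\lambda_2\le\dots$ and $0=\mu_0<\mu_1\le\dots$ be the Dirichlet and Neumann eigenvalues of a bounded Lipschitz domain $\Omega\subset\mathbb R^d$, $d\ge2$. Set
$$N_D(E)=\#\{j:\lambda_j\le E\},\qquad N_N(E)=\#\{j:\mu_j<E\},$$
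$$W(E)=\frac{v_d\,|\Omega|}{(2\pi)^d}E^{d/2},\qquad B(E)=\frac{v_{d-1}|\partial\Omega|}{(2\pi)^{d-1}}E^{(d-1)/2},$$
where $v_d$ is the volume of the unit ball of $\mathbb R^d$. Pólya conjectured that, for all $E>0$,
$$N_D(E)\le W(E)\le N_N(E).\tag{1.1}$$
This is true for tiling domains [Pol, Kel], and it is true in general up to a constant factor [Ber, LY, Kro]. Filonov, Levitin, Polterovich and Sher [FLPS] proved it for the disk and, in the Dirichlet case, for all balls. It is also known for various products and sectors [Lap, FS, HW].

Our problem is the high-energy form of the conjecture: does (1.1) hold for all large $E$, and from which point on? Ivrii's expansion [Ivr]
$$N_{D/N}(E)=W(E)\mp\tfrac14B(E)+o(E^{(d-1)/2})$$
answers the first question for smooth domains whose periodic billiard orbits form a null set. It gives no control of the threshold. The closest results without a dynamical hypothesis that we know of are those of Frank and Larson [FL1, FL2]. They obtain two-term asymptotics, uniformly over convex bodies, for Riesz means of every positive order, but not for the counting function itself. Jiang and Lin [JL] prove the Dirichlet inequality above an explicit threshold, with the loss of a factor $1+\epsilon$.

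In the plane our result is the following.

**Theorem 1.** *There are absolute constants $j_0$ and $\rho_0$ such that every bounded convex domain $\Omega\subset\mathbb R^2$ satisfies*
$$\mu_j\le\frac{4\pi j}{|\Omega|}\le\lambda_j\qquad\text{for all }j\ge j_0 .$$
*If the diameter of $\Omega$ is at least $\rho_0$ times its width, these inequalities hold for all $j\ge1$.*

In particular the whole conjecture holds for very eccentric ellipses and long stadia. Theorem 2 below treats all dimensions: every convex body of inradius $r$ satisfies (1.1), with a margin $B(E)/25$, once $r\sqrt E$ exceeds a dimensional constant. We do not prove the conjecture for the remaining low eigenvalues (see Remark 5.1).

Our treatment of narrow planar domains draws on the work of Hillairet and Marzuola [HM] on partially rectangular billiards. Using the adiabatic ansatz of [BSS], they compare the Dirichlet form with a form that splits into Fourier modes. They then estimate each mode in one dimension, under a non-resonance assumption. In Section 3 we use their comparison to count eigenvalues when $r\sqrt E$ is bounded. When $r\sqrt E$ is large, we compare instead with the free Laplacian and take Fourier modes along small pieces of the boundary (Section 4). We prove that only a limited proportion of these modes can resonate at once. The one dimensional estimates are in an appendix.

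Several other ideas are borrowed. The division according to the size of $r\sqrt E$ is that of [FL2]. Section 4.3 combines Friedlander's index argument [Fri] with a finite dimensional form of inside–outside duality and of the spectral shift function [EP, Pus]. The matrix of Section 4.4 is essentially the identity plus Bogomolny's transfer operator [Bog]. Proposition 4.4 is a uniform, smoothed version of the asymptotics of the scattering phase of a convex obstacle [MR], and uses a decomposition by distance to the boundary as in [See]. Finally, for a fixed smooth body, Safarov's formula [SV] suggests that orbits with $n$ bounces can move the counting function by at most $B/2n$, which is less than $B/4$ for $n\ge3$. We do not use that formula.

## 2. The setting

From now on $\Omega$ is convex, with boundary $\Gamma$, outer normal $\nu$ and inradius $r$. We put $\varepsilon=1$ for the Dirichlet condition and $\varepsilon=-1$ for the Neumann condition. Laplacians are nonnegative.

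Both spectra depend continuously on a convex body for the Hausdorff distance [Hen, §2.3]. Our bounds are uniform, so we may assume that $\Gamma$ is smooth. To pass to the limit, one applies them at energies slightly above $E$ if $\varepsilon=1$, and slightly below if $\varepsilon=-1$. After a dilation we take $E=1$, and we write $N$, $W$, $B$ for the values at that energy.

Surface area is monotone under inclusion of convex bodies. With the origin at an incenter, the $y$-neighbourhood of $\Omega$ lies in $(1+y/r)\Omega$. Hence
$$\operatorname{area}\{\operatorname{dist}(\cdot,\Omega)=y\}\le(1+y/r)^{d-1}|\Gamma|,\qquad|\Omega|\le r|\Gamma|.\tag{2.1}$$
Consider a grid of cubes of side $L\le r$, and a ball $U$ of radius $\rho\ge L$. Comparing volumes gives
$$\#\{Q:Q\cap\Gamma\ne\emptyset\}\le C|\Gamma|L^{1-d},\qquad\#\{Q:Q\cap\Gamma\cap U\ne\emptyset\}\le C(\rho/L)^{d-1}.\tag{2.2}$$

A convex set satisfies $\mu_1\ge\pi^2/\mathrm{diam}^2$ [PW, Beb]. By Neumann bracketing, both counting functions at energy $\lambda$ are therefore bounded by the number of grid cubes of side $(d\lambda)^{-1/2}$ that meet the domain. In particular
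$$N_{D/N}(\lambda)\le C|\Omega|\lambda^{d/2}\qquad(\lambda\ge1,\ r\ge1).\tag{2.3}$$

For $r>1$, call $x\in\Gamma$ *flat* if a ball of radius $\sqrt r$ contained in $\Omega$ touches $\Gamma$ at $x$. The first part of the next lemma goes back to McMullen [McM].

**Lemma 2.1.** *The flat points have area at least $(1-r^{-1/2})^{d-1}|\Gamma|$. If $x$ is flat, then $|\nu(y)-\nu(x)|\le2|y-x|/\sqrt r$ for all $y\in\Gamma$.*

*Proof.* Let $s=\sqrt r$. The centers of the balls of radius $s$ contained in $\Omega$ form a convex set $\Omega_s\supset(1-s/r)\Omega$. The nearest point projection onto $\Omega_s$ is $1$-Lipschitz and maps the flat points onto $\partial\Omega_s$. This proves the first claim.

If $x$ is flat, then $x-s\nu(x)+s\nu(y)\in\overline\Omega$. Using the supporting hyperplanes at $y$ and then at $x$, we get
$$\tfrac s2|\nu(y)-\nu(x)|^2\le(y-x)\cdot\nu(y)\le(y-x)\cdot(\nu(y)-\nu(x)).\qquad\square$$

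## 3. Adiabatic approximation

In this section $d=2$, $w_0$ is fixed, and
$$\Omega=\{0<x<\ell,\ f_-(x)<y<f_+(x)\},\qquad0\le f_\pm\le w_0 .$$
The height $h=f_+-f_-$ is concave. Constants may depend on $w_0$.

### 3.1. Comparing $a_I$ and $q_I$

For a compact interval $I\subset(0,\ell)$, let $\Omega_I$ be the part of $\Omega$ above $I$, and let $q_I(u)=\int_{\Omega_I}|\nabla u|^2$. Put $t=(y-f_-)/h$. Expand $u=\sum u_n(x)e_n(t)$ in the orthonormal sine basis of $L^2(0,1)$, with $n\ge1$, if $\varepsilon=1$. Use the cosine basis, with $n\ge0$, if $\varepsilon=-1$. As in [HM], set
$$D=\partial_x+\big((1-t)f_-'+tf_+'\big)\partial_y,\qquad a_I(u)=\int_{\Omega_I}|Du|^2+|\partial_yu|^2 .$$
Since $Dt=0$, Plancherel's formula gives
$$a_I(u)=\sum_n\int_I\Big(|u_n'|^2+\frac{\pi^2n^2}{h^2}|u_n|^2\Big)h\,dx,\qquad\|u\|^2=\sum_n\int_I|u_n|^2h\,dx.\tag{3.1}$$

**Lemma 3.1.** *If $|f_\pm'|\le\delta$ on $I$, then $(1+\delta)^{-2}q_I\le a_I\le(1+\delta)^2q_I$.*

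*Proof.* The shear that sends $\nabla u$ to $(Du,\partial_yu)$ has norm at most $1+\delta$, and so does its inverse. $\square$

### 3.2. Summing over $n$

Let $S_D(h)=\sum_{n\ge1}(1-\pi^2n^2/h^2)_+^{1/2}$ and $S_N=1+S_D$.

**Lemma 3.2.** *As $\ell\to\infty$, uniformly in $\Omega$,*
$$N_{D/N}=\frac1\pi\int_0^\ell S_{D/N}(h(x))\,dx+o(\ell).$$

*Proof.* Let $\delta=1/m$ with $m$ a large integer, and cut $[\delta\ell,(1-\delta)\ell]$ into $m^2$ equal intervals $I$. On these, convexity gives $|f_\pm'|\le w_0/(\delta\ell)$ and $|h'|/h\le1/(\delta\ell)$. So Lemma 3.1 applies for large $\ell$, and $h$ varies on each $I$ by a factor at most $e^\delta$.

Impose either boundary condition at the ends of $I$, and freeze $h$ in (3.1). By min-max, the number of eigenvalues of the $n$-th summand below $1+O(\delta)$ is
$$\frac1\pi\int_I\Big(1-\frac{\pi^2n^2}{h^2}\Big)_+^{1/2}dx+O(\sqrt\delta\,|I|+1).$$
It is zero for $n>w_0$. By the bound preceding (2.3), the two end pieces of $\Omega$ have $O(1+\delta\ell)$ Neumann eigenvalues in $[0,1]$. Dirichlet–Neumann bracketing along the cuts now gives the formula with an error $O(\sqrt\delta\,\ell+\delta^{-2})$, and $\delta$ is arbitrarily small. $\square$

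**Proposition 3.3.** *There is $\ell_0=\ell_0(w_0)$ such that $N_D\le W\le N_N$ whenever $\ell\ge\ell_0$.*

*Proof.* We have $W=\frac1\pi\int_0^\ell\frac h4\,dx$. The function $s\mapsto(1-\pi^2s^2/h^2)_+^{1/2}$ on $[0,\infty)$ is strictly decreasing on its support and has integral $h/4$. Hence $S_D(h)<h/4<S_N(h)$ for $h>0$.

By continuity, $S_N(h)-h/4\ge c>0$ on $[0,w_0]$, and the Neumann inequality follows from Lemma 3.2. If $\sup h<\pi$, then $N_D=0$. Otherwise $h\ge1$ on an interval of length $\ell/2$, where $h/4-S_D(h)\ge c>0$. Lemma 3.2 again concludes. $\square$

## 4. Large inradius

Now $d\ge2$ is arbitrary. The symbol $o(\cdot)$ refers to $r\to\infty$, uniformly in $\Omega$.

### 4.1. Preliminary reduction

Fix an even Schwartz function $\phi$ of integral $1$, nonincreasing on $[0,\infty)$, with $\operatorname{supp}\hat\phi\subset[-1,1]$. One can take a multiple of $\int_x^\infty y\psi(y)^2dy$, with $\psi$ real, even and $\hat\psi\in C_c^\infty(-\frac12,\frac12)$. Set
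$$\tau=r^{1+1/d},\qquad k=1+\varepsilon r^{-1-1/(2d)},\qquad g=1_{[-k,k]}*\tau\phi(\tau\,\cdot).$$
Then $g$ is even, takes values in $[0,1]$, is nonincreasing on $[0,\infty)$, and $\operatorname{supp}\hat g\subset[-\tau,\tau]$. For every $n$,
$$|g(\mu)-1_{\mu<k}|\le C_n\langle\tau(\mu-k)\rangle^{-n}\qquad(\mu\ge0).\tag{4.1}$$
Put $p(\lambda)=-\frac d{d\lambda}g(\sqrt\lambda)\ge0$ for $\lambda>0$, and $p=0$ elsewhere.

Let $H_0$ be the Laplacian of $\mathbb R^d$. Let $H$ be that of $\mathcal O=\mathbb R^d\setminus\overline\Omega$, with the chosen boundary condition. Define
$$g_0=(2\pi)^{-d}\int g(|\xi|)\,d\xi,\qquad F(x)=g(\sqrt H)(x,x)-g_0 .$$
By finite speed of propagation, $F$ vanishes at distance greater than $\tau$ from $\Omega$.

We place $\Omega$ in a flat cubic torus $\mathbb T$ of side $R>\operatorname{diam}\Omega+10\tau$. Let $N_{\mathbb T}(\lambda)$ count the eigenvalues of $\mathbb T$ below $\lambda$. Let $N_\Gamma(\lambda)$ count those of $\mathbb T\setminus\Gamma$, with the boundary condition imposed on both sides of $\Gamma$.

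**Lemma 4.1.** *We have*
$$\varepsilon(N-W)\le-\varepsilon\int_{\mathcal O}F\,dx-\int p\cdot\varepsilon(N_{\mathbb T}-N_\Gamma)\,d\lambda+o(B).$$

*Proof.* Finite speed of propagation gives the identity
$$\int p\,(N_\Gamma-N_{\mathbb T})\,d\lambda=\operatorname{Tr}g(\sqrt{\Delta_\Omega})-|\Omega|g_0+\int_{\mathcal O}F\,dx .$$
By (2.1), $|\Omega|g_0=W+O(|\Omega|\,|k-1|)=W+o(B)$. Since $\varepsilon\tau(k-1)=r^{1/(2d)}$, the bounds (4.1) and (2.3) give $\varepsilon N\le\varepsilon\operatorname{Tr}g(\sqrt{\Delta_\Omega})+o(B)$. $\square$

We will show that the first term on the right is $B/4+o(B)$, and that the integral subtracted from it is larger.

### 4.2. The exterior term

#### 4.2.1. Away from the boundary

A ray issued from a point of $\mathcal O$ misses $\Omega$ in at least one time direction. This determines the spectral measure of a wave packet, up to a small error.

**Lemma 4.2.** *Let $1\le\rho\le\tau$. Let $\chi$ be real, with $|\partial^\alpha\chi|\le C_\alpha\rho^{-|\alpha|}$, and supported in a ball of radius $\rho$ whose center is at distance at least $3\rho$ from $\Omega$. Then $|\int\chi^2F|\le C\rho^{d-2}$.*

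*Proof.* Choose coordinates with $\Omega\subset\{x_d<0\}$ and $\operatorname{supp}\chi\subset\{x_d\ge2\rho\}$. For $u=\chi e^{ix\cdot\xi}$, put
$$I(\xi)=\langle g(\sqrt H)u,u\rangle-\langle g(\sqrt{H_0})u,u\rangle .$$
Plancherel's formula gives $\int\chi^2F=(2\pi)^{-d}\int I(\xi)\,d\xi$. We claim that, for every $n$,
$$|I(\xi)|\le C_n\rho^d\langle\rho(|\xi|-k)\rangle^{-n}\quad\text{and}\quad|I(\xi)|\le C_n\rho^d\langle\rho\xi_d\rangle^{-n}.\tag{4.2}$$
For $s\ge1$, the set where $|\xi_d|$ and $||\xi|-k|$ are both at most $s/\rho$ has volume $O(s^d\rho^{-2})$. So (4.2) implies the lemma.

For the first bound we may assume $a:=||\xi|-k|\ge1/\rho$. We have
$$\|(H-|\xi|^2)^nu\|\le C_n\rho^{d/2}\big((|\xi|+\rho^{-1})/\rho\big)^n.$$
If $\mu\ge0$ and $|\mu-|\xi||\ge a/2$, then $|\mu^2-|\xi|^2|\ge ca(|\xi|+\rho^{-1})$. The spectral measure of $u$ for $\sqrt H$ therefore gives these $\mu$ a mass $O(\rho^d(\rho a)^{-2n})$. For the other $\mu$, (4.1) gives $g(\mu)=1_{|\xi|<k}+O((\rho a)^{-n})$. The same holds for $H_0$, and the main terms cancel.

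For the second bound, complex conjugation lets us assume $\beta:=\rho\xi_d\ge1$. We use only that $0\le g\le1$, so we may rescale to $\rho=1$. Apply Lemma A.1 in the variable $x_d$, with values in $L^2(\mathbb R^{d-1})$. It gives a Schwartz function $\tilde u$ such that $\|u-\tilde u\|=O(\beta^{-n})$. Moreover $e^{-itH_0}\tilde u$ and its $x_d$-derivative are $O(\beta^{-n}(1+t)^{-2})$ in $L^2(x_d<1)$ for $t\ge0$.

Let $\theta(x_d)$ be smooth, equal to $0$ for $x_d\le\frac12$ and to $1$ for $x_d\ge1$. Following Cook's method, we differentiate $e^{itH}\theta e^{-itH_0}\tilde u$. The derivative has norm $\|[H_0,\theta]e^{-itH_0}\tilde u\|$. So this vector has a limit $u_+$ as $t\to+\infty$, and $\|u_+-u\|=O(\beta^{-n})$. For every real $s$,
$$\langle e^{-isH}u_+,u_+\rangle=\lim_{t\to+\infty}\langle\theta e^{-i(t+s)H_0}\tilde u,\theta e^{-itH_0}\tilde u\rangle=\langle e^{-isH_0}\tilde u,\tilde u\rangle .$$
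Thus the spectral measure of $u_+$ for $H$ equals that of $\tilde u$ for $H_0$. The second bound follows. $\square$

#### 4.2.2. Near the boundary

Let $F_0(y)=(2\pi)^{-d}\int_{|\xi|<1}\cos(2y\xi_d)\,d\xi$. This function is integrable, and Fourier inversion gives
$$\int_0^\infty F_0(y)\,dy=\tfrac14(2\pi)^{1-d}v_{d-1}.\tag{4.3}$$

**Lemma 4.3.** *The function $F$ is bounded uniformly in $\Omega$. For each $y>0$, we have $F(x+y\nu(x))=-\varepsilon F_0(y)+o(1)$, uniformly over flat points $x$.*

*Proof.* Each point of $\mathcal O$ is the center of a unit half-ball contained in $\mathcal O$. Hence $H^1(\mathcal O)\subset L^s(\mathcal O)$ for some $s>2$, with a constant depending only on $d$ [AF, Theorem 4.12]. This implies $e^{-tH}(x,x')\le Ct^{-C}$ for $t\le1$ [Dav, §2.4]. So the spectral function satisfies $1_{H\le\lambda}(x,x)\le C(1+\lambda)^C$, and $F$ is bounded.

Now take a sequence of domains with $r\to\infty$, each having a flat point at $0$ with normal $(0,\dots,0,1)$. They lie in $\{x_d<0\}$ and contain balls that exhaust this half-space.

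Let $f\in C_c^\infty(x_d>0)$ and $a>0$. The functions $(H+a)^{-1}f$ are bounded in $H^1(\mathcal O)$. In the Dirichlet case, the weak limits of their extensions by zero belong to $H_0^1(x_d>0)$. In the Neumann case, we can pass to the limit against any test function in $C_c^\infty(\mathbb R^d)$, because $\mathcal O\cap\{x_d<0\}$ locally has measure tending to $0$. In both cases the limit is the resolvent of the upper half-space applied to $f$.

It follows that $\langle e^{-tH}f,f\rangle$ converges to its half-space value. The heat kernels are locally equicontinuous in $\{x_d>0\}$ by interior regularity, so they converge pointwise. By the continuity theorem for Laplace transforms, the spectral function at $(0,y)$ converges to that of the half-space. The latter is continuous in $\lambda$, and equals $(2\pi)^{-d}v_d-\varepsilon F_0(y)$ at $\lambda=1$. We conclude with (4.1) and the polynomial bound above. $\square$

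#### 4.2.3. Summing over the distance

**Proposition 4.4.** *We have $\int_{\mathcal O}F\,dx=-\varepsilon B/4+o(B)$.*

*Proof.* Fix a large $M$. Let $d_M$ be the convolution of $\operatorname{dist}(\cdot,\Omega)$ with a radial mollifier of radius $M/4$. Put $\chi_M=\chi_0(d_M/M)$, where $\chi_0$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

Decompose $1-\chi_M$ with a Whitney partition of unity of $\mathcal O$. Each piece $\chi$ can be written $\frac14(\chi+\tilde\chi)^2-\frac14(\chi-\tilde\chi)^2$, where $\tilde\chi$ is a cutoff equal to $1$ on its support. So Lemma 4.2 applies to the pieces that meet the support of $F$. By (2.1), there are at most $C|\Gamma|\rho^{1-d}(1+\rho/r)^{d-1}$ pieces of size about $\rho$. Summing over dyadic $\rho\in[cM,\tau]$ gives
$$\Big|\int(1-\chi_M)F\Big|\le C|\Gamma|\,(M^{-1}+r^{-1/d}).$$

For the rest we use the coordinates $x+y\nu(x)$, with $x\in\Gamma$ and $0<y<3M$. Their Jacobian $J$ is at least $1$, and $\int_\Gamma(J-1)=o(|\Gamma|)$ by (2.1). Above flat points, $\chi_M=\chi_0(y/M)+o(1)$. Lemmas 2.1 and 4.3 and dominated convergence give
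$$\int\chi_MF=-\varepsilon|\Gamma|\int_0^\infty\chi_0(y/M)F_0(y)\,dy+o(|\Gamma|).$$
Let $r\to\infty$, then $M\to\infty$, and use (4.3). $\square$

### 4.3. Comparing $N_{\mathbb T}$ and $N_\Gamma$

Let $q_\zeta(u,v)=\int_{\mathbb T\setminus\Gamma}(\nabla u\cdot\nabla\bar v-\zeta u\bar v)$. For $\zeta$ outside the spectrum of $\mathbb T$ and $f,f'\in C^\infty(\Gamma)$, we define a layer potential $u_f$ and a form $M_\zeta$.

- If $\varepsilon=1$, then $u_f\in H^1(\mathbb T)$ solves $q_\zeta(u_f,v)=\int_\Gamma f\bar v$ for all $v\in H^1(\mathbb T)$. We set $M_\zeta(f,f')=\int_\Gamma u_f\overline{f'}$.
- If $\varepsilon=-1$, then $u_f\in H^1(\mathbb T\setminus\Gamma)$ has jump $f$ across $\Gamma$ and solves $q_\zeta(u_f,v)=0$ for all $v\in H^1(\mathbb T)$. We set $M_\zeta(f,f')=q_\zeta(u_f,v')$, where $v'$ is any function with jump $f'$.

In both cases $M_\zeta$ is holomorphic in $\zeta$, and
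$$\varepsilon\operatorname{Im}M_\zeta(f,f)=\operatorname{Im}\zeta\,\|u_f\|^2,\qquad M_\lambda(f,f)=q_\lambda(u_f,u_f)\quad(\lambda\in\mathbb R).\tag{4.4}$$

Let $K(\zeta)$ be the matrix of $M_\zeta$ on a finite, linearly independent family. For real $\lambda$, let $n_-(\lambda)$ be the number of negative eigenvalues of $K(\lambda)$. For $\operatorname{Im}\zeta>0$, let $\Theta(\zeta)=\sum|\arg\mu|$, where $\mu$ runs over the eigenvalues of $K(\zeta)$ with algebraic multiplicity.

**Lemma 4.5.** *For almost every $\lambda$ we have $\varepsilon(N_{\mathbb T}-N_\Gamma)(\lambda)\ge n_-(\lambda)$. The Poisson integral of $n_-$ is $\Theta/\pi$.*

*Proof.* By (4.4), $q_\lambda$ is negative definite on a space of potentials $u_f$ of dimension $n_-(\lambda)$. If $\varepsilon=1$, this space lies in $H^1(\mathbb T)$ and is $q_\lambda$-orthogonal to $H_0^1(\mathbb T\setminus\Gamma)$. Adding it to a maximal negative subspace of the latter gives $N_{\mathbb T}\ge N_\Gamma+n_-$. If $\varepsilon=-1$, it lies in $H^1(\mathbb T\setminus\Gamma)$ and is $q_\lambda$-orthogonal to $H^1(\mathbb T)$. This gives $N_\Gamma\ge N_{\mathbb T}+n_-$.

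For $\operatorname{Im}\zeta>0$ the eigenvalues satisfy $\varepsilon\operatorname{Im}\mu>0$. So $\Theta=\varepsilon\operatorname{Im}\operatorname{Tr}\log K$ is bounded and harmonic. Outside a discrete set of real $\lambda$, the matrix $K(\lambda)$ is Hermitian and invertible, and $\Theta$ has the boundary value $\pi n_-(\lambda)$. $\square$

We need the classical kernels of these forms. Let $G$ be the Green function of $\mathbb T$ at $\zeta$. If $\varepsilon=1$, then
$$M_\zeta(f,f')=\iint_{\Gamma\times\Gamma}G(x-y)f(y)\overline{f'(x)}.\tag{4.5}$$
If $\varepsilon=-1$, Maue's formula reads
$$M_\zeta(f,f')=\iint_{\Gamma\times\Gamma}G(x-y)\Big[(\nu\wedge\nabla f)(y)\cdot\overline{(\nu\wedge\nabla f')(x)}-\zeta\,\nu(x)\cdot\nu(y)f(y)\overline{f'(x)}\Big].\tag{4.6}$$
To check it in any dimension, regard $J_f=f\nu\,dS$ as a $1$-form. The regular part of $du_f$ is
$$V=G*dd^*J_f-J_f=G*(\zeta J_f-d^*dJ_f).$$
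Green's formula gives $M_\zeta(f,f')=-\langle V,J_{f'}\rangle$, which is (4.6). The first expression for $V$ shows that the kernel is $\nu(x)\cdot\nabla^2G(x-y)\nu(y)$ when $f$ and $f'$ have disjoint supports.

### 4.4. Boundary modes

Fix $\delta\in(0,\frac14)$. Constants may now depend on $\delta$, except those written $C_d$. Put
$$L=(\log r)^2,\qquad\Lambda=2\sqrt d\,L .$$
A quantity is *negligible* if it is $O(L^{-n})$ for every $n$. Any power of $L$ times $r^{-1/2}$ is negligible.

Take $\chi\in C_c^\infty((0,1)^d)$ with $0\le\chi\le1$ and $\int\chi^2\ge1-\delta$. For each cube $Q$ of a grid of side $L$, let $\chi_Q$ be the rescaled copy of $\chi$ in $Q$, and let $m_Q=\int_\Gamma\chi_Q^2$. By averaging over translations, we can choose the grid so that $\sum m_Q\ge(1-\delta)|\Gamma|$. We keep only the cubes with $m_Q>0$ that contain a flat point $x_Q$. By Lemma 2.1 this lowers the sum by $o(|\Gamma|)$.

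Identify $T_Q=\nu(x_Q)^\perp$ isometrically with $\mathbb R^{d-1}$, and set
$$\Xi=\{\delta\le|\xi|\le1-\delta\},\qquad\sigma(\xi)=\tfrac12(1-|\xi|^2)^{-\varepsilon/2}.$$
Our family consists of the restrictions to $\Gamma$ of the functions
$$f_{Q,\xi}(x)=\big(\Lambda^{d-1}\sigma(\xi)\big)^{-1/2}\chi_Q(x)\,e^{i\xi\cdot(x-x_Q)},\qquad\xi\in\Xi\cap\tfrac{2\pi}\Lambda\mathbb Z^{d-1}\subset T_Q .$$
Within distance $2L^3$ of $x_Q$, Lemma 2.1 shows that $\Gamma$ is a graph over the tangent plane, with negligible height and slope. In particular the family is linearly independent. By (2.2) it has $O(B)$ elements. We put
$$B'=(2\pi)^{1-d}|\Xi|\sum_Qm_Q\ \ge\ (1-C_d\delta-o(1))B.\tag{4.7}$$

Let $\hat\chi_Q$ be the Fourier transform of $\chi_Q(x_Q+\cdot)$ restricted to $T_Q$. For every $n$,
$$|\hat\chi_Q(\eta)|\le C_nL^{d-1}\langle L\eta\rangle^{-n}.\tag{4.8}$$

We estimate $K(\zeta)$ uniformly on the segment
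$$|\operatorname{Re}\zeta-1|\le r^{-1/2},\qquad\operatorname{Im}\zeta=r^{-2}.\tag{4.9}$$
The Green function of $\mathbb T$ is the periodization of the exponentially decaying Green function of $\mathbb R^d$. We take $R$ so large, depending on $\Omega$, that replacing one by the other changes $K$ negligibly in trace norm. From now on $G$ is the Green function of $\mathbb R^d$.

Write $A=-i\varepsilon K(\zeta)$, and let $A_{QQ'}$ be its blocks. Norms of matrices are Hilbert–Schmidt norms.

#### 4.4.1. Nearby cubes

**Lemma 4.6.** *If $Q\ne Q'$ and $|x_Q-x_{Q'}|\le L^3$, then $A_{QQ'}$ is negligible. The block diagonal part of $A$ is $A_0+A_1$, where $A_0$ is Hermitian and*
$$\operatorname{Tr}A=B'+o(B),\qquad\|A_0\|^2\le B'+o(B),\qquad\|A_1\|^2=o(B).$$

*Proof.* In (4.5) or (4.6), project $\Gamma$ on its tangent plane at $x_Q$ and replace $\zeta$ by $1+i0$. The functions, their gradients, the normals and the surface element change negligibly. The kernel $G$ changes by a negligible multiple of $1+|x-y|^{2-d}$, which is locally integrable on the plane. So the matrix entries change negligibly.

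On a hyperplane, the outgoing Green function acts as the Fourier multiplier $\frac i2(1-|\eta|^2+i0)^{-1/2}$. Formula (4.6) multiplies this by $|\eta|^2-1$. In both cases the multiplier is locally integrable, grows at most linearly, and equals $i\varepsilon\sigma$ on the unit ball.

By (4.8), we may replace it, with negligible error, by a function in $C_c^\infty$ that agrees with it for $|\eta|\le1-\delta/2$. The new kernel is Schwartz. For $Q\ne Q'$ the supports are at distance at least $cL$, which proves the first claim.

For $Q=Q'$ we use (4.8) and the smoothness of $\sigma$ near $\Xi$. The entry of index $(\xi,\xi')$ is
$$\Lambda^{1-d}\,\widehat{\chi_Q^2}(\xi-\xi')+O\big(L^{-1}\langle L(\xi-\xi')\rangle^{-n}\big).$$
Let $A_0$ be given by the first term. Up to negligible errors, its diagonal entries are $\Lambda^{1-d}m_Q$. By Parseval's formula and $\chi_Q^4\le\chi_Q^2$, the same number bounds the squared norm of each row. The block has $(\Lambda/2\pi)^{d-1}(|\Xi|+o(1))$ rows, and we sum over $Q$. $\square$

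#### 4.4.2. Distant cubes

Let $Z$ be the part of $A$ made of the blocks with $|x_Q-x_{Q'}|>L^3$.

**Lemma 4.7.** *We have $\|Z\|^2\le B+o(B)$ and $\operatorname{Tr}Z^2=o(B)$.*

*Proof.* For such a pair of cubes write $x_Q-x_{Q'}=\rho\omega$ with $|\omega|=1$, and put $G_{QQ'}=G(\rho\omega)$. The asymptotics of Hankel functions give
$$4|G_{QQ'}|^2=(1+o(1))(2\pi\rho)^{1-d}e^{-2\rho\operatorname{Im}\sqrt\zeta}.\tag{4.10}$$
Summing over dyadic values of $\rho$ with (2.2) and (4.9), we get
$$\sum_{Q,Q'}L^{2d-3}|G_{QQ'}|^2\le C|\Gamma|\,\frac{\log r}L=o(B).\tag{4.11}$$

Put $b=1$ if $\varepsilon=1$, and $b=-(\omega\cdot\nu(x_Q))(\omega\cdot\nu(x_{Q'}))$ if $\varepsilon=-1$. Since $\rho>L^3$, the same asymptotics show that the kernel of $M_\zeta$, for $x\in Q$ and $y\in Q'$, is
$$G_{QQ'}\big(b\,e^{i\omega\cdot(x-x_Q)}e^{-i\omega\cdot(y-x_{Q'})}+O(L^{-1})\big).$$
The functions $f_{Q,\xi}$ satisfy Bessel's inequality with a uniform constant. Hence, in Hilbert–Schmidt norm,
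$$A_{QQ'}=-i\varepsilon G_{QQ'}\big(b\,e_Q(\omega)e_{Q'}(\omega)^*+O(L^{d-2})\big).\tag{4.12}$$
Here $\omega_Q$ is the projection of $\omega$ on $T_Q$, and $e_Q(\omega)$ is the vector with entries $(\Lambda^{d-1}\sigma(\xi))^{-1/2}\hat\chi_Q(\xi-\omega_Q)$. Its squared norm is $O(L^{d-1})$.

The block $A_{Q'Q}$ has the same form with $-\omega$ in place of $\omega$. For $\xi\in\Xi$ we have $|\xi-\omega_Q|+|\xi+\omega_Q|\ge2\delta$, so $\langle e_Q(\omega),e_Q(-\omega)\rangle$ is negligible. Therefore $\operatorname{Tr}(A_{QQ'}A_{Q'Q})=O(L^{2d-3}|G_{QQ'}|^2)$. By (4.11), $\operatorname{Tr}Z^2=o(B)$.

Next let $c_Q=|\omega\cdot\nu(x_Q)|$. If $|\omega_Q|>1-\delta/2$, then $e_Q(\omega)$ is negligible. Otherwise $\sigma(\omega_Q)^{-1}=2c_Q^\varepsilon$, and Parseval's formula with (4.8) gives
$$\|e_Q(\omega)\|^2\le2c_Q^\varepsilon m_Q+O(L^{d-2}).$$
Since $b^2=(c_Qc_{Q'})^{1-\varepsilon}$, equations (4.10)–(4.12) yield
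$$\|Z\|^2\le(1+o(1))\sum\frac{c_Qc_{Q'}\,m_Qm_{Q'}}{(2\pi\rho)^{d-1}}+o(B).$$
The sum runs over the distant pairs with $|\omega_Q|,|\omega_{Q'}|\le1-\delta/2$. For these pairs the cosines are bounded below. The cosines and the distance thus change by a factor $1+o(1)$ when $x_Q,x_{Q'}$ are replaced by other points of $\Gamma\cap Q$ and $\Gamma\cap Q'$. So the sum is at most $1+o(1)$ times
$$\iint_{\Gamma\times\Gamma}\frac{|\omega\cdot\nu(x)|\,|\omega\cdot\nu(y)|}{(2\pi|x-y|)^{d-1}},\qquad\omega=\frac{x-y}{|x-y|}.$$

By convexity, each ray that enters $\Omega$ at $x$ meets $\Gamma$ at exactly one other point $y$. The Jacobian of $y\mapsto\omega$ is $|\omega\cdot\nu(y)|\,|x-y|^{1-d}$, and the integral of $|\omega\cdot\nu(x)|$ over the corresponding hemisphere is $v_{d-1}$. The double integral therefore equals $B$. $\square$

### 4.5. A non-resonance estimate

**Proposition 4.8.** *If $R$ is large enough, depending on $\Omega$, then*
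$$\int p\cdot\varepsilon(N_{\mathbb T}-N_\Gamma)\,d\lambda\ge\Big(\frac{11}{12\pi}-C_d\delta-o(1)\Big)B.$$

*Proof.* Let $\zeta$ satisfy (4.9), and write $A=X+iY$ with $X$ and $Y$ Hermitian. The Hermitian and anti-Hermitian parts of $Z$ have squared norms $\frac12(\|Z\|^2\pm\operatorname{Re}\operatorname{Tr}Z^2)$. Lemmas 4.6 and 4.7 thus give, up to errors $o(B)$,
$$\operatorname{Tr}X=B',\qquad\operatorname{Tr}Y=0,\qquad\|X\|^2\le B'+\tfrac12B,\qquad\|Y\|^2\le\tfrac12B .$$

Let $x_j+iy_j$ be the eigenvalues of $A$. By (4.4), $x_j>0$. Putting $A$ in triangular form in an orthonormal basis shows that $\sum x_j^2\le\|X\|^2$ and $\sum y_j^2\le\|Y\|^2$. Lemma A.2 now gives
$$\begin{aligned}\Theta(\zeta)&=\sum_j\Big(\frac\pi2+\arctan\frac{\varepsilon y_j}{x_j}\Big)\\&\ge2\operatorname{Tr}X-\tfrac23\|X\|^2+\tfrac{2\varepsilon}3\operatorname{Tr}Y-\tfrac16\|Y\|^2\\&\ge\tfrac43B'-\tfrac5{12}B-o(B).\end{aligned}$$
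By (4.7), this is at least $(\frac{11}{12}-C_d\delta-o(1))B$.

It remains to return to the real axis. Let $P$ be the Poisson kernel at height $r^{-2}$. The total variation of $p$ is $O(\tau)$, so $\|p(\cdot+s)-p\|_{L^1}\le\min(2,C\tau|s|)$. As $\tau r^{-2}\to0$, we get $\|p-p*P\|_{L^1}=o(1)$. Since $0\le n_-\le CB$, Lemma 4.5 gives
$$\int p\cdot\varepsilon(N_{\mathbb T}-N_\Gamma)\ge\int p\,n_-=\frac1\pi\int p(\lambda)\,\Theta(\lambda+ir^{-2})\,d\lambda+o(B).$$
Finally $\Theta\ge0$, and $p$ has mass $1-o(1)$ on $|\lambda-1|\le r^{-1/2}$. $\square$

## 5. Pólya's inequalities

The estimates of Section 4 combine into the general statement.

**Theorem 2.** *For each $d\ge2$ there is $\kappa_d$ with the following property. If $\Omega\subset\mathbb R^d$ is a bounded convex domain of inradius $r$, and $r\sqrt E\ge\kappa_d$, then*
$$N_D(E)\le W(E)-\tfrac1{25}B(E),\qquad N_N(E)\ge W(E)+\tfrac1{25}B(E).$$

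*Proof.* By Section 2 we may take $\Gamma$ smooth and $E=1$. Lemma 4.1 and Propositions 4.4 and 4.8 give
$$\varepsilon(N-W)\le\Big(\frac14-\frac{11}{12\pi}+C_d\delta+o(1)\Big)B .$$
We have $\frac{11}{12\pi}-\frac14>0.0417$. It suffices to fix $\delta$ small and then take $r$ large. $\square$

Adding the adiabatic estimate gives the planar result.

**Corollary 5.1.** *There is an absolute constant $C_0$ such that (1.1) holds for every bounded convex $\Omega\subset\mathbb R^2$ whenever $\sqrt E\operatorname{diam}\Omega\ge C_0$.*

*Proof.* Take $E=1$. If $r\ge\kappa_2$, use Theorem 2. Otherwise the width of $\Omega$ is at most $3r\le w_0:=3\kappa_2$, by Blaschke's inequality. After a rigid motion, $\Omega$ is as in Section 3, with $\ell\ge\operatorname{diam}\Omega-w_0$. Proposition 3.3 applies if $C_0>\ell_0+w_0$. $\square$

*Proof of Theorem 1.* Suppose that (1.1) holds whenever $W(E)>j-1$. If $W(\lambda_j)<j$, it fails at any $E\ge\lambda_j$ with $j-1<W(E)<j$. If $W(\mu_j)>j$, it fails at $E=\mu_j$. Hence $W(\mu_j)\le j\le W(\lambda_j)$, which is the desired pair of inequalities.

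Since $W(E)\le E\operatorname{diam}^2\Omega$, Corollary 5.1 gives the first claim for any $j_0\ge C_0^2+1$.

For the second claim it remains to check (1.1) when $\sqrt E\operatorname{diam}\Omega<C_0$. If the width $w$ is at most $\operatorname{diam}\Omega/\rho_0$, with $\rho_0$ large, then $w\sqrt E<\pi$ and $W(E)\le1$. Thus $N_D(E)=0\le W(E)\le1\le N_N(E)$. $\square$

**Remark 5.1.** By Theorem 1 and Blaschke's selection theorem, the planar convex case of the conjecture is reduced to finitely many eigenvalues on a compact family of shapes. We do not treat these, and we have not computed $j_0$, $\rho_0$ or $\kappa_d$. The constant $\frac1{25}$ is not optimal.

**Remark 5.2.** For $d\ge3$, Theorem 2 covers all but finitely many eigenvalues of each convex body, but gives no bound on their number that is independent of the shape. For a long cylinder, the analogue of Section 3 requires the semiclassical inequality for Riesz means of order $\frac12$ on the cross-section, at all energies. Our argument does not provide it.

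## Appendix A. One dimensional estimates

Fix $b\in C_c^\infty(\frac12,2)$ equal to $1$ near $1$, and let $D_y=-i\partial_y$.

**Lemma A.1.** *Let $a$ be a smooth function with values in a Hilbert space, compactly supported in $y\ge2$. For $\beta\ge1$, put $u=ae^{i\beta y}$ and $\tilde u=b(D_y/\beta)u$. Then, for all $n$ and all $t\ge0$,*
$$\|u-\tilde u\|\le C_n\beta^{-n}\|a\|_{H^n},\qquad\|e^{-itD_y^2}\tilde u\|_{H^1(y<1)}\le C_n\beta^{-n}(1+t)^{-2}\|a\| .$$

*Proof.* The first bound holds because $|\eta-\beta|\ge c\beta$ on the support of $1-b(\eta/\beta)$. The kernel of $e^{-itD_y^2}b(D_y/\beta)$ is
$$\frac\beta{2\pi}\int e^{i(\beta(y-y')\eta-t\beta^2\eta^2)}b(\eta)\,d\eta .$$
For $y\le1$ and $y'\ge2$, the derivative of the phase has modulus at least $\beta|y-y'|+t\beta^2$. Its second derivative is at most twice this quantity in modulus. After repeated integration by parts, the kernel and its $y$-derivative are $O(\beta^2(\beta|y-y'|+t\beta^2)^{-m})$ for every $m$. Young's inequality gives the second bound. $\square$

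**Lemma A.2.** *For $x>0$ and $y\in\mathbb R$,*
$$\frac\pi2+\arctan\frac yx\ \ge\ 2x-\frac23x^2+\frac23y-\frac16y^2 .$$

*Proof.* With $y=tx$, the right side is $\frac23(3+t)x-\frac16(4+t^2)x^2$. It is negative if $t\le-3$. For $t>-3$ we maximize in $x$, and it remains to show that
$$\Phi(t)=\frac\pi2+\arctan t-\frac{2(3+t)^2}{3(4+t^2)}$$
is nonnegative. We compute
$$\Phi'(t)=\frac{t\,(15t^3+20t^2-12t+20)}{3(1+t^2)(4+t^2)^2}.$$
The cubic is positive for $t\ge0$. By Descartes' rule it has exactly one negative root. So the only local minimum of $\Phi$ is at $0$. Since $\Phi(-3)>0$ and $\Phi(0)=\frac{\pi-3}2>0$, the claim follows. $\square$
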